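\documentclass[reqno]{amsart}

\usepackage[british]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Con}{\mathbb{C}}
\newcommand{\cl}{c\ell}
\newcommand{\Der}{\mathrm{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Idl}{Idl}
\DeclareMathOperator{\Tors}{Tors}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
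\DeclareMathOperator{\ann}{ann}

\begin{document}

\title[A proper class of localising subcategories]{Congruence frames and a proper class of localising subcategories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 It has been an open problem whether the localising subcategories of a compactly generated triangulated category always form a set.
 We show in ZFC that they need not. We first use Manuell's characterisation of congruence frames to classify the localising subcategories
 generated by modules over a commutative absolutely flat ring of cardinality less than $\aleph_\omega$: they correspond to the congruences
 on the frame of ideals. We then construct a Boolean ring of cardinality $\aleph_\omega$ for which a proper class of such subcategories
 have the same congruence. Finally, we deduce that this ring, and the integral polynomial ring in $\aleph_\omega$ variables,
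 have a proper class of cohomological Bousfield classes.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Although there is a proper class of spectra, Ohkawa \cite{Ohkawa} found that they determine only a set of Bousfield classes.
The same holds in every well generated tensor triangulated category \cite{IyengarKrause}. Bousfield classes are particular localising
subcategories, and one would like to know whether the localising subcategories also form a set. This question, and its analogue for the
cohomological Bousfield classes of Hovey \cite{Hovey}, belong to the basic open problems on compactly generated categories;
see \cite{HPS,HoveyPalmieri,CGR} for discussion.

For the derived category of a commutative noetherian ring the answer is positive, by Neeman's classification \cite{NeemanChromatic}.
Without the noetherian hypothesis there can be many more Bousfield classes than sets of primes \cite{NeemanOddball,DwyerPalmieri}.
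Stevenson \cite{Stevenson} classifies the localising subcategories over semi-artinian absolutely flat rings, and shows that over the
other absolutely flat rings some cohomological Bousfield classes are not Bousfield classes. All these constructions yield only sets of
subcategories. Stanley \cite{Stanley} does obtain a proper class of t-structures on $\Der(\mathbb{Z})$, but the distinctions between them
are lost on closing under desuspension. To our knowledge, no compactly generated category was known to have a proper class of localising
subcategories.

In this paper we give such a category. Theorem~\ref{thm:main} provides a Boolean ring of cardinality $\aleph_\omega$ whose derived category
has a proper class of localising subcategories and a proper class of cohomological Bousfield classes. No axioms beyond ZFC are used.
Since the example is the derived category of a commutative ring, it settles the question for localising tensor ideals as well.
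The particular case of spectra is not decided here.

In Section~\ref{section:classification} we use the idea of Manuell \cite{Manuell} that a congruence frame can be recognised by the presence of its \emph{clear}
elements, which correspond to Boolean quotients. Over an absolutely flat ring the clear elements are supplied by injective modules.
This leads to Theorem~\ref{thm:classification}: below $\aleph_\omega$, congruences classify the localising subcategories generated by modules.
For a counterexample, subcategories with the same congruence must be separated by modules that are far from
injective, and we use modules which lack certain joins that exist in a Boolean quotient.

The construction of these modules draws on two sources. Lemma~\ref{lem:one_step} is a form of Shelah's black box, as used for
cotorsion-free abelian groups in \cite{CornerGobel,GobelShelah}. It makes $\Hom$ vanish, but not $\Ext$. To remove the higher $\Ext$ groups
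we take an infinite tensor product with one factor for each $\aleph_n$. Infinite tensor products already occur in
\cite{NeemanOddball,DwyerPalmieri}, and factors of increasing cardinality are used in the non-descendable ring maps of Aoki \cite{Aoki} and
Zelich \cite{Zelich}. The step which allows these methods to be combined is the exchange argument of Proposition~\ref{prop:exchange}.

\section{Background}

We refer to \cite{PicadoPultr} for frames, to \cite{Golan} for torsion theories and to \cite{HPS} for localising subcategories.
All rings are commutative.

\subsection{Congruence frames and clear elements}

The congruences on a frame $L$ form a frame $\Con L$. We write $\nabla_a$ for the congruence generated by $(0,a)$.

A \emph{strictly zero-dimensional biframe} consists of a frame $\cM_0$ and subframes $\cM_1$ and $\cM_2$ which generate it,
such that each element of $\cM_1$ has a complement in $\cM_0$ and $\cM_2$ is the subframe generated by these complements.
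The \emph{closure} $\cl(a)$ of $a \in \cM_0$ is the largest element of $\cM_1$ below $a$. We call $a$ \emph{clear} if it is the largest
element having closure $\cl(a)$. The clear elements of $\Con L$ are the congruences whose quotients are Boolean.

\begin{theorem}[{Manuell \cite[Section 5]{Manuell}}]\label{thm:manuell}
 For a strictly zero-dimensional biframe $\cM$, the frame homomorphism $\Con \cM_1 \to \cM_0$ given by $\nabla_c \mapsto c$ is an
 isomorphism if and only if each element of $\cM_1$ is the closure of a clear element.
\end{theorem}

\subsection{Absolutely flat rings and localising subcategories}

A ring $R$ is \emph{absolutely flat} if all its modules are flat. Equivalently, each finitely generated ideal is generated by an idempotent.
Boolean rings are examples, as is any algebra over a field which is generated by idempotents. The ideals of such a ring form a frame
$\Idl R$, in which $I \cap J = IJ$. An absolutely flat ring of cardinality at most $\aleph_n$ has global dimension at most $n+1$
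\cite{Osofsky}.

A \emph{torsion class} will always be hereditary, so it is a class of modules closed under submodules, quotients, extensions and direct sums.
Such a class is generated by its cyclic members, and its torsion-free modules are closed under injective hulls.
The torsion classes form a frame $\Tors R$, in which meets are intersections \cite{Golan}.
We write $\langle M \rangle$ for the torsion class generated by $M$.

A \emph{localising subcategory} of the derived category $\Der(R)$ is a full triangulated subcategory closed under direct sums.
It is automatically closed under summands and under derived tensor products with arbitrary complexes. It contains every bounded above
complex whose terms belong to it, and hence every filtered colimit of modules which belong to it. We write $\Loc(\mathcal{X})$ for the
localising subcategory generated by $\mathcal{X}$. The \emph{cohomological Bousfield class} of an object $N$ is the localising subcategory
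\[
 {}^\perp N = \{X \mid \Hom_{\Der(R)}(X, N[j]) = 0 \text{ for all } j \in \mathbb{Z}\}.
\]
When we say that some subcategories form a \emph{proper class}, we mean that for every cardinal $\kappa$ there are $\kappa$ distinct ones
among them.

\section{Localising subcategories and congruences}\label{section:classification}

Throughout this section $R$ is absolutely flat. The following identification is essentially known (compare
\cite{BorceuxKelly,GolanSimmons}), but clear elements give a particularly short proof.

\begin{proposition}\label{prop:torsion}
 There is an isomorphism $\Con(\Idl R) \cong \Tors R$ which sends $\nabla_I$ to $\langle I \rangle$.
\end{proposition}
\begin{proof}
 By flatness, the modules with $IM = M$ form a torsion class, as do the modules with $IM = 0$. These classes are generated by $I$ and
 by $R/I$ respectively. It follows that $I \mapsto \langle I \rangle$ is an injective frame homomorphism.
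 The classes $\langle I \rangle$ and $\langle R/I \rangle$ have zero intersection and their join contains $R$, so they are complements.
 Moreover, every torsion class is a join of classes $\langle R/I \rangle$. Thus $\Tors R$ is the total part of a strictly zero-dimensional
 biframe with first part $\Idl R$. The closure of $\cT$ is given by the largest ideal which belongs to $\cT$.

 Fix an ideal $I$, let $J$ be the injective hull of $R/I$ and consider the torsion class $\mathcal{D} = \{M \mid \Hom(M,J) = 0\}$.
 The image of a map $I \to J$ meets $R/I$ in a module of $\langle I \rangle \cap \langle R/I \rangle = 0$, so the map is zero.
 Hence $I \in \mathcal{D}$. As $R/I$ has no nonzero submodule in $\mathcal{D}$, we have $\cl(\mathcal{D}) = \langle I \rangle$.
 If also $\cl(\cT) = \langle I \rangle$, then $R/I$ is $\cT$-torsion-free. Then so is $J$, and $\cT \subseteq \mathcal{D}$.
 Therefore $\mathcal{D}$ is clear and Theorem~\ref{thm:manuell} applies.
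\end{proof}

We define the \emph{congruence of} a localising subcategory to be the one corresponding to the torsion class generated by the cohomology
modules of its objects. Supports with values in a congruence frame have also been studied by Sanders \cite{Sanders}.

The complexes with cohomology in a torsion class $\cT$ form a localising subcategory. So the modules in $\Loc(\cT)$ are exactly those in
$\cT$, and $\cT \mapsto \Loc(\cT)$ is an order embedding. To find its image we adapt a familiar descent argument (see \cite{Mathew}).

\begin{lemma}\label{lem:descent}
 If $R$ has finite global dimension, then the modules in any localising subcategory $\cL$ form a torsion class.
\end{lemma}
\begin{proof}
 Closure under sums and extensions is immediate, and closure under quotients will follow from closure under submodules.
 Let $M$ be a module in $\cL$ and first take a cyclic submodule $T \cong R/I$. Tensoring the inclusion with $T$ gives an exact sequence
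 $0 \to T \to M' \to Q \to 0$ of $R/I$-modules, where $M' = M \otimes T$ lies in $\cL$. Choose $d \ge 1$ at least as large as the global
 dimension. Tensoring the sequence with the powers of $Q$ and splicing, we obtain a complex
 \[
  C = (M' \to M' \otimes Q \to \dots \to M' \otimes Q^{\otimes d})
 \]
 in $\cL$ whose only cohomology is $T$ in degree $0$ and $Q^{\otimes(d+1)}$ in degree $d$.
 Since $\Ext^{d+1}(Q^{\otimes(d+1)},T) = 0$, the module $T$ is a summand of $C$. So $T \in \cL$.

 Each quotient $P$ of $T$ satisfies $P \cong P \otimes T$ and so lies in $\cL$ too. A finitely generated submodule of $M$ is a finite
 extension of such quotients, for varying $T$, and any submodule is a filtered union of finitely generated ones.
\end{proof}

\begin{theorem}\label{thm:classification}
 Suppose $R$ is absolutely flat and has finite global dimension, as is the case when $|R| < \aleph_\omega$. Then the localising
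 subcategories of $\Der(R)$ generated by modules form a frame isomorphic to $\Con(\Idl R)$.
 If $R$ is countable, these are all of the localising subcategories.
\end{theorem}
\begin{proof}
 By Lemma~\ref{lem:descent}, the subcategories generated by modules are those of the form $\Loc(\cT)$. Now apply
 Proposition~\ref{prop:torsion}. A countable absolutely flat ring is hereditary, so each complex over it is isomorphic in $\Der(R)$ to the
 sum of its shifted cohomology modules.
\end{proof}

If a module $X$ contains a copy of $R$, then $\Loc(X)$ has the largest congruence. In the situation of the theorem this forces
$\Loc(X) = \Der(R)$. We will see that at $\aleph_\omega$ such modules can generate a proper class of different subcategories.

\section{Fillers and tame modules}\label{section:fillers}

Fix a finite or countable field $k$. In this section $\theta$ is an uncountable regular cardinal and \emph{small} means of cardinality less
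than $\theta$.

Let $A$ be the $k$-algebra generated by idempotents $e_{i,\xi}$ for $i,\xi < \theta$, subject to $e_{i,\xi}\,e_{i,\zeta} = 0$ for
$\xi \ne \zeta$. It is absolutely flat and has cardinality $\theta$. Concretely, let $\theta \cup \{\infty\}$ be the one-point
compactification of the discrete space $\theta$. Then $A$ is the ring of locally constant $k$-valued functions on
$(\theta \cup \{\infty\})^\theta$, and $e_{i,\xi}$ is the characteristic function of $\{p \mid p_i = \xi\}$.
We write $M_p$ for the stalk of a module $M$ at a point $p$ of this space.

Put $\eps_\xi = 1$ if the ordinal $\xi$ is even and $\eps_\xi = 0$ if it is odd.

\begin{definition}
 Let $y$ and $z$ be elements of an $A$-module and let $i < \theta$. We call $y$ an \emph{$i$-filler} for $z$ if
 $e_{i,\xi}\,y = \eps_\xi\, e_{i,\xi}\, z$ for all $\xi < \theta$.
\end{definition}

The idempotents $e_{i,\xi}$ with $\xi$ even have no join among the idempotents of $A$, though they acquire one in the Boolean quotient of
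$\Idl A$ by its largest dense congruence. A filler plays the part of the product of $z$ with this missing join.
In an injective module all fillers exist.

Let $E$ be the $A$-module with generators $z_s$, indexed by the finite sequences $s$ in $\theta$, and with relations saying that
$z_{s^\frown i}$ is an $i$-filler for $z_s$. Note that $|E| \le \theta$. The next lemma is immediate, with the second part following by
recursion on the length of $s$.

\begin{lemma}\label{lem:test}
 Let $H$ be an $A$-module.
 \begin{enumerate}[(1)]
  \item If no nonzero element of $H$ has an $i$-filler for every $i$, then $\Hom_A(E,H) = 0$.
  \item If $H$ has a nonzero submodule $H'$ such that each element of $H'$ has an $i$-filler in $H'$ for every $i$,
        then $\Hom_A(E,H) \ne 0$.
 \end{enumerate}
\end{lemma}

\begin{definition}
 An $A$-module is \emph{tame} if the annihilator of each of its elements is generated by a small set.
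\end{definition}

Since $A$ is tame and intersections of ideals are products, direct sums of tame modules are tame and so are free modules.
The union of a chain of tame modules is also tame.

We need to know that tame modules lack fillers, and that this persists when certain functors are applied.
Call a $k$-linear endofunctor $F$ of the category of vector spaces \emph{small} if each element of $F(V)$ is in the image of $F(V_0)$ for
some small subspace $V_0 \subseteq V$. If $N$ is an $A$-module, then $A$ acts on $F(N)$ by functoriality.

\begin{proposition}\label{prop:small_functor}
 If $N$ is tame and $F$ is small, then $\Hom_A(E,F(N)) = 0$.
\end{proposition}
\begin{proof}
 Take $y \in F(N)$. Choose a small subspace $N_0 \subseteq N$ and an element $y_0 \in F(N_0)$ which maps to $y$.
 Since $\theta$ is regular, some small set $\Gamma_y$ of the idempotents $e_{i,\xi}$ generates a subalgebra $A_y$ containing generators
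 for the annihilators of all the elements of $N_0$. For an idempotent $a \in A$, put
 \[
  U_y(a) = \{c \in A_y \mid ca = a\}.
 \]
 We claim that whether $ay = 0$ depends only on $U_y(a)$.

 If $m \in N_0$ and $am = 0$, then $a$ lies in the ideal generated by finitely many elements of $A_y \cap \ann(m)$. As $A_y$ is absolutely
 flat, this ideal is generated by an idempotent of $A_y \cap \ann(m)$. Hence $am = 0$ if and only if $U_y(a)$ meets $\ann(m)$.
 So the kernel $K$ of the linear map $a\colon N_0 \to N$ depends only on $U_y(a)$. The functor $F$ is exact, because exact sequences of
 vector spaces split. Thus $ay = 0$ if and only if $y_0$ is in the image of $F(K)$, and the claim follows.

 Now suppose $z \in F(N)$ has an $i$-filler for every $i$. Choose $i$ such that no $e_{i,\xi}$ lies in $\Gamma_z$.
 The functions in $A_z$ do not depend on the $i$-th coordinate, so $U_z(e_{i,\xi}) = \{1\} = U_z(1)$ for all $\xi$.
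 By the claim, if $e_{i,\xi}\,z = 0$ for some $\xi$, then $z = 0$.

 Let $y$ be an $i$-filler for $z$. Choose an even $\xi$ and an odd $\zeta$ such that $e_{i,\xi}, e_{i,\zeta} \notin \Gamma_y$.
 The automorphism of $A$ which swaps these two generators fixes $A_y$ pointwise, and so $U_y(e_{i,\xi}) = U_y(e_{i,\zeta})$.
 Since $e_{i,\zeta}\,y = 0$, the claim gives $e_{i,\xi}\,z = e_{i,\xi}\,y = 0$. Therefore $z = 0$ and Lemma~\ref{lem:test} applies.
\end{proof}

On the other hand, a tame module can be arranged to acquire fillers in all of its quotients below a given size.

\begin{lemma}\label{lem:one_step}
 Let $\lambda$ be an infinite cardinal, $M$ a tame module, $w \in M$ and $i < \theta$. There is a tame module $M' \supseteq M$ such that for
 every homomorphism $h\colon M' \to H$ with $|H| < \lambda$, the element $h(w)$ has an $i$-filler in $h(M')$.
\end{lemma}
\begin{proof}
 Let $P$ be the set of pairs $(\alpha,\beta)$ with $\alpha < \beta < \lambda$. Let $G$ be the direct sum of $M$ and the free module on
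 generators $x_{\nu,\alpha}$, where $\alpha < \lambda$ and $\nu$ ranges over the sequences in $P$ of length less than $\theta$.
 Then $G$ is tame. For $\eta\colon \theta \to P$ and $\xi < \theta$, put
 \[
  u_\eta(\xi) = x_{\eta|\xi,\alpha} - x_{\eta|\xi,\beta}, \qquad \text{where } \eta(\xi) = (\alpha,\beta).
 \]
 Form $M'$ by adjoining to $G$ a generator $y_\eta$ for each $\eta$, subject to the relations
 \begin{equation}\label{eq:relations}
  e_{i,\xi}\,y_\eta = e_{i,\xi}\,(\eps_\xi\, w + u_\eta(\xi)) \qquad (\xi < \theta).
 \end{equation}
 If $p_i = \infty$, then the relations vanish at $p$ and $M'_p$ is the sum of $G_p$ and the vector space with basis the $y_\eta$.
 If $p_i = \xi$, then the relations at $p$ just eliminate each $y_\eta$, so $M'_p = G_p$ with $y_\eta = \eps_\xi w + u_\eta(\xi)$.
 In particular, $G \to M'$ is injective on stalks and we may regard $G$ as a submodule of $M'$.

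 We show that $M'$ is tame. Take $m = g + \sum_{l=1}^r a_l\, y_{\eta_l}$, where $g \in G$ and the $\eta_l$ are distinct.
 Let $c$ be the idempotent generating the ideal $(a_1,\dots,a_r)$. Choose $\delta < \theta$ so that for $\xi \ge \delta$ the sequences
 $\eta_l|\xi$ are distinct from each other and from the finitely many $\nu$ which occur in $g$.

 Suppose $c(p) = 1$, so that $a_l(p) \ne 0$ for some $l$. If $p_i = \infty$, then $a_l(p)$ is the coefficient of $y_{\eta_l}$ in $m_p$.
 If $p_i = \xi \ge \delta$ and $\eta_l(\xi) = (\alpha,\beta)$, then it is the coefficient of $x_{\eta_l|\xi,\alpha}$ in $m_p$.
 In both cases $m_p \ne 0$. So if $am = 0$, the support of $ac$ is contained in $\{p \mid p_i < \delta\}$. By compactness, $ac$ is then a
 finite sum of elements $ac\,e_{i,\xi}$ with $\xi < \delta$. Writing $Z = \{1-c\} \cup \{e_{i,\xi} \mid \xi < \delta\}$, we conclude that
 \[
  \ann(m) = \sum_{e \in Z} e \cdot \ann(em).
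 \]
 The set $Z$ is small and each $em$ lies in the tame module $G$. Hence $\ann(m)$ is generated by a small set.

 Finally, let $h\colon M' \to H$ be a homomorphism with $|H| < \lambda$. We define $\eta$ by recursion. Given $\eta|\xi$, there are
 $\alpha < \beta < \lambda$ with $h(x_{\eta|\xi,\alpha}) = h(x_{\eta|\xi,\beta})$, and we set $\eta(\xi) = (\alpha,\beta)$.
 Then $h(u_\eta(\xi)) = 0$ for all $\xi$. By \eqref{eq:relations}, $h(y_\eta)$ is an $i$-filler for $h(w)$.
\end{proof}

\begin{proposition}\label{prop:large_tame}
 Let $\mathcal{H}$ be a set of $A$-modules such that $\Hom_A(E,H) = 0$ for all $H \in \mathcal{H}$. Then there is a tame module
 $M \supseteq A$ such that $\Hom_A(M,H) = 0$ for all $H \in \mathcal{H}$.
\end{proposition}
\begin{proof}
 Take an infinite $\lambda$ exceeding the cardinality of every member of $\mathcal{H}$. Put $M^0 = A$. To obtain $M^{n+1}$ from $M^n$,
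 well-order the pairs $(w,i) \in M^n \times \theta$ and apply Lemma~\ref{lem:one_step} to each in turn, taking unions at limit stages.
 The module $M = \bigcup_n M^n$ is tame. For any $h\colon M \to H$ with $H \in \mathcal{H}$, each element of $h(M)$ has an $i$-filler in
 $h(M)$ for every $i$. So $h(M) = 0$ by Lemma~\ref{lem:test}.
\end{proof}

\section{Tame products and a proper class of localising subcategories}\label{section:proper_class}

For $n \ge 1$, let $A_n$ and $E_n$ be the algebra and the module of the previous section for $\theta = \aleph_n$.
Unadorned tensor products are now taken over $k$. For a set $S$ of positive integers, let $R_S$ be the tensor product of the algebras $A_n$
with $n \in S$, and let $R$ be the tensor product of all of them. Then $R$ is absolutely flat and has cardinality $\aleph_\omega$.
When $k = \mathbb{F}_2$ it is a Boolean ring. For finite $S$ we write $E_S$ for the $R_S$-module $\bigotimes_{n \in S} E_n$,
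with $R_\emptyset = E_\emptyset = k$.

\begin{definition}
 Suppose $N_n$ is a tame $A_n$-module containing $A_n$ for each $n \ge 1$. The \emph{tame product} of these modules is the union of the
 increasing sequence of $R$-modules
 \[
  N_1 \otimes \dots \otimes N_n \otimes R_{\{n+1,n+2,\dots\}}.
 \]
\end{definition}

A tame product contains $R$ and so is faithfully flat. For each finite $S$ it can be written as $(\bigotimes_{n \in S} N_n) \otimes W$,
where $W$ is a module over the tensor product of the remaining algebras.

In the $\Ext$ groups below, an $R$-module in the second argument is restricted to the subring indicated. The remaining algebras then act on
the $\Ext$ group through that argument.

\begin{lemma}\label{lem:lowest_degree}
 Let $S$ and $S'$ be disjoint. Let $Y$ be an $R_S$-module, $Y'$ an $R_{S'}$-module and $N$ an $R$-module.
 If $\Ext^j_{R_S}(Y,N) = 0$ for $j < m$, then $\Ext^j_{R_{S \cup S'}}(Y \otimes Y',N) = 0$ for $j < m$ and
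 \[
  \Ext^m_{R_{S \cup S'}}(Y \otimes Y',N) \cong \Hom_{R_{S'}}\bigl(Y',\Ext^m_{R_S}(Y,N)\bigr).
 \]
\end{lemma}
\begin{proof}
 The tensor product of free resolutions of $Y$ and $Y'$ is a free resolution of $Y \otimes Y'$. The resulting double complex gives a first
 quadrant spectral sequence
 \[
  \Ext^p_{R_{S'}}\bigl(Y',\Ext^q_{R_S}(Y,N)\bigr) \Rightarrow \Ext^{p+q}_{R_{S \cup S'}}(Y \otimes Y',N),
 \]
 whose terms vanish for $q < m$.
\end{proof}

Each factor $E_n$ delays the first nonzero $\Ext$ group into a tame product by one degree. This is where the increasing cardinals are needed.

\begin{lemma}\label{lem:depth}
 If $N$ is a tame product and $S$ is finite, then $\Ext^j_{R_S}(E_S,N) = 0$ for $j < |S|$.
\end{lemma}
\begin{proof}
 We use induction on $|S|$, the empty case being trivial. Let $n = \max S$, put $S' = S \setminus \{n\}$ and let $m = |S'|$.
 By the inductive hypothesis and Lemma~\ref{lem:lowest_degree}, it suffices to show that $E_n$ has no nonzero map to
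 $\Ext^m_{R_{S'}}(E_{S'},N)$.

 Write $N = N_n \otimes W$, where $R_{S'}$ acts on $W$. The $A_n$-module in question is $F(N_n)$ for the functor
 \[
  F(V) = \Ext^m_{R_{S'}}(E_{S'}, V \otimes W).
 \]
 Both $R_{S'}$ and $E_{S'}$ have cardinality at most $\aleph_{n-1}$, so $E_{S'}$ has a resolution by free modules of rank at most
 $\aleph_{n-1}$. A cocycle on this resolution takes its values in $V_0 \otimes W$ for some subspace $V_0$ of cardinality at most
 $\aleph_{n-1}$. Thus $F$ is small with respect to $\theta = \aleph_n$, and Proposition~\ref{prop:small_functor} gives the result.
\end{proof}

We now exchange the modules $E_n$ for tame modules, one at a time. Since each exchange only involves $\Hom$ in the lowest degree, we never
need to compute an $\Ext$ group of one of the large modules of Proposition~\ref{prop:large_tame}.

\begin{proposition}\label{prop:exchange}
 For every set $\cN$ of tame products there is a tame product $X$ such that $\Ext^j_R(X,N) = 0$ for all $N \in \cN$ and all $j$.
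\end{proposition}
\begin{proof}
 Write $[n] = \{1,\dots,n\}$. We choose tame $A_n$-modules $M_n \supseteq A_n$ by recursion so that, with
 $M_{[n]} = M_1 \otimes \dots \otimes M_n$, we have
 \begin{equation}\label{eq:invariant}
  \Ext^j_{R_{[n] \cup S}}(M_{[n]} \otimes E_S, N) = 0 \qquad \text{for } j < n + |S|
 \end{equation}
 whenever $N \in \cN$ and $S$ is a finite set of integers greater than $n$. For $n = 0$ this is Lemma~\ref{lem:depth}.

 Suppose \eqref{eq:invariant} holds for $n-1$. For each $N \in \cN$ and each finite set $S$ of integers greater than $n$,
 put $m = n-1+|S|$ and consider the $A_n$-module
 \[
  H_{N,S} = \Ext^m_{R_{[n-1] \cup S}}(M_{[n-1]} \otimes E_S, N).
 \]
 The corresponding $\Ext$ groups in degrees below $m$ vanish. So Lemma~\ref{lem:lowest_degree} gives
 \[
  \Hom_{A_n}(E_n,H_{N,S}) \cong \Ext^m_{R_{[n] \cup S}}(M_{[n-1]} \otimes E_{S \cup \{n\}}, N),
 \]
 which is zero by the hypothesis for $n-1$ applied to $S \cup \{n\}$. The modules $H_{N,S}$ form a set, so
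 Proposition~\ref{prop:large_tame} provides a tame $M_n \supseteq A_n$ with $\Hom_{A_n}(M_n,H_{N,S}) = 0$ for all $N$ and $S$.
 Applying Lemma~\ref{lem:lowest_degree} with $Y' = M_n$ shows that the groups in \eqref{eq:invariant} vanish for $j \le m$, as required.

 Let $X$ be the tame product of the $M_n$. For each $n$ we can write $X = M_{[n]} \otimes W$. Taking $S = \emptyset$ in
 \eqref{eq:invariant} and applying Lemma~\ref{lem:lowest_degree} with $Y' = W$, we find that $\Ext^j_R(X,N) = 0$ for $j < n$.
 Since $n$ is arbitrary, all of these groups vanish.
\end{proof}

\begin{theorem}\label{thm:main}
 For every ordinal $\gamma$ there are $R$-modules $(X_\alpha)_{\alpha < \gamma}$, each containing $R$, such that
 $\Ext^j_R(X_\beta,X_\alpha) = 0$ for all $j$ whenever $\alpha < \beta$.
 Consequently, $\Der(R)$ has a proper class of localising subcategories, each generated by a single module and each having the largest
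 congruence. It also has a proper class of cohomological Bousfield classes.
\end{theorem}
\begin{proof}
 Choose the tame product $X_\beta$ by applying Proposition~\ref{prop:exchange} to $\{X_\alpha \mid \alpha < \beta\}$.
 Let $\alpha < \beta$. Then $\Loc(X_\beta) \subseteq {}^\perp X_\alpha$, whereas $X_\alpha \notin {}^\perp X_\alpha$ because $X_\alpha$ is
 nonzero. So $\Loc(X_\alpha) \ne \Loc(X_\beta)$. Similarly, $X_\beta$ lies in ${}^\perp X_\alpha$ but not in ${}^\perp X_\beta$.
\end{proof}

By Theorem~\ref{thm:classification}, the cardinal $\aleph_\omega$ is the least at which the modules over an absolutely flat ring can generate
a proper class of localising subcategories. The conclusion also passes to more familiar rings.

\begin{corollary}
 Let $B$ be a ring which has $R$ as a quotient. Then $\Der(B)$ has a proper class of localising subcategories and a proper class of
 cohomological Bousfield classes. This applies to the polynomial rings over $\mathbb{Z}$ and over $k$ in $\aleph_\omega$ variables, and to
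 the free Boolean ring on $\aleph_\omega$ generators.
\end{corollary}
\begin{proof}
 It is enough to show that if $X$ and $N$ are $R$-modules with $\Ext^*_R(X,N) = 0$, then $\Ext^*_B(X,N) = 0$, for then the proof of
 Theorem~\ref{thm:main} can be repeated over $B$. There is a change of rings spectral sequence
 \[
  \Ext^p_R(\Tor^B_q(X,R),N) \Rightarrow \Ext^{p+q}_B(X,N).
 \]
 As $B \to R$ is surjective, the two actions of $R$ on $\Tor^B_q(X,R)$ agree. The flat module $X$ is a filtered colimit of free $R$-modules,
 so $\Tor^B_q(X,R) \cong X \otimes_R \Tor^B_q(R,R)$. This module lies in $\Loc(X) \subseteq {}^\perp N$ in $\Der(R)$, and hence every term
 of the spectral sequence vanishes. For the examples, note that $R$ has cardinality $\aleph_\omega$ and take $k = \mathbb{F}_2$ in the
 Boolean case.
\end{proof}

\begin{remark}
 The modules $X_\alpha$ are faithfully flat, so they all have the same Bousfield class as $R$. Thus the whole proper class is invisible to
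 Ohkawa's theorem, just as it is invisible to congruences. The construction depends on having infinitely many distinct infinite cardinals
 available inside the ring. It therefore does not decide the question for spectra, or for countable rings which are not covered by
 Theorem~\ref{thm:classification} or by the earlier classifications.
\end{remark}

\end{document}
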